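\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\B}{\mathscr{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Red}{\mathrm{Red}}

\begin{document}
\title[Universal optimality of the golden class]{Universal optimality of the golden class:\\ sharp Kronecker limit inequalities for real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kronecker limit formulas express zeta values of an ideal class of a real quadratic field as finite sums over reduced numbers. We determine how small these values can be. Normalize the zeta function of a wide ideal class to have residue $1$. For every $s>0$, its minimum over all classes of all real quadratic fields is attained only by $\mathbb{Q}(\sqrt5)$. At $s=1$ this is a sharp inequality for Zagier's sums of the Herglotz function. At $s=\frac12$ it is a sharp inequality for the Ramanujan period function, which we show computes the central value. These results follow from a real quadratic analogue of Montgomery's theorem on minimal theta functions: among all probability measures on planar lattices that are invariant under the diagonal flow, the golden orbit is the unique minimizer of the mean theta function, at every scale.
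\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Motivation}

Our starting point is the function
\begin{equation*}
\mathcal F_1(x):=\sum_{n=1}^\infty\Big(\psi(nx)+\frac1{2nx}-\log(nx)\Big)-\frac12\Big(\gamma-\log\frac{2\pi}{x}\Big),\qquad x>0,
\end{equation*}
where $\psi=\Gamma'/\Gamma$ and $\gamma$ is Euler's constant. The series comes from Ramanujan's Lost Notebook. Choie and Kumar \cite{ck} named $\mathcal F_1$ the \emph{Ramanujan period function}, and identified $-\mathcal F_1$ with the member $s=\frac12$ of the family $\psi_s^+$ of Lewis and Zagier \cite{lz}. They also asked which zeta functions are governed by the higher Herglotz functions of odd index, and introduced a modified zeta function for that purpose.

In Section \ref{period} we observe that the unmodified zeta function $\zeta(s,\B)$ of a narrow ideal class $\B$ is governed by $\psi_s^+$ throughout $\mathrm{Re}(s)>0$. One family of finite sums therefore contains the central value, the Kronecker limit formula of Herglotz \cite{her} and Zagier \cite{zag}, and the higher formulas of Vlasenko and Zagier \cite{vz}. This paper answers the question: \emph{which ideal class makes these sums smallest?}

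For imaginary quadratic fields the answer is classical. By work of Rankin \cite{ran}, Cassels, Diananda and Ennola, the hexagonal lattice minimizes the Epstein zeta function for every $s>0$. Montgomery \cite{mon} explained this by showing that it minimizes the theta function at every scale. The case $s=1$ is the theorem of Osgood, Phillips and Sarnak \cite{ops} on the determinant of the Laplacian of a flat torus.

Now let $K$ be a real quadratic field of discriminant $D$, and let $\varepsilon>1$ generate its totally positive units. Put $\B^*:=\B\cdot(\sqrt D)$, so that $\B\cup\B^*$ is a wide ideal class. With $\phi:=(1+\sqrt5)/2$, define
\begin{equation}\label{Z}
Z(s,\B):=\frac{D^{s/2}\big(\zeta(s,\B)+\zeta(s,\B^*)\big)}{2\log\varepsilon},\qquad
Z_*(s):=\frac{5^{s/2}\zeta(s)L(s,\chi_5)}{2\log\phi}.
\end{equation}
Each $Z(s,\B)$ has residue $1$ at $s=1$, and $Z_*$ belongs to the single class of $\mathbb Q(\sqrt5)$. We prove that
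\begin{equation}\label{intro}
Z(s,\B)-Z_*(s)>0\qquad\text{for all $s>0$, whenever } D\ne5 .
\end{equation}

Our main theorem, stated in Section \ref{optimal}, is stronger. It concerns theta functions rather than zeta functions, and all invariant measures of the diagonal flow rather than closed orbits only. It does not follow from Montgomery's theorem: the hexagonal lattice does not lie on the golden orbit, and other orbits do better than the golden one for part of the time. We have to show that every such gain is repaid. The repayment comes from a convexity inequality for consecutive complete quotients of a continued fraction (Lemma \ref{pairing}).

The closest earlier results known to us are the following. At very small scales our theorem reduces to the inequality $\min|Q|\le\sqrt{D/5}$ of Korkine--Zolotarev, Markov and Hurwitz. Duke, Imamo\=glu and T\'oth \cite{dit} revisited Hecke's integral formula \cite{hec} for the constant term at $s=1$ and studied related invariants of real quadratic classes. Bengoechea, Herrero and Imamo\=glu \cite{bhi} proved Kaneko's conjecture that the golden ratio minimizes the real part of the normalized cycle integral of $j$. That is an extremal statement of the same kind for a different function.

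Section \ref{arith} gives the consequences for the Kronecker limit formulas, and all proofs are in Section \ref{proofs}. Our results concern the size of these sums and not their arithmetic nature. Radchenko and Wheeler \cite{rw} proved the algebraicity of Stark's invariants in mixed signature. The totally even case of Stark's conjecture, which motivates the study of the Herglotz function in \cite{rz}, is not settled here.

\section{Period functions and zeta values}\label{period}

For $x>0$ and $\mathrm{Re}(s)>1$, let
\[
\psi_s^+(x):=\sideset{}{^*}\sum_{p,q\ge0}\frac1{(px+q)^{2s}},
\]
where the star omits $(0,0)$ and gives weight $\frac12$ to the other terms with $pq=0$. By \cite[Proposition 6.1]{ck},
\begin{equation}\label{cont}
\psi_s^+(x)=\sum_{n\ge1}\Big(\zeta(2s,nx)-\frac{(nx)^{-2s}}2+\frac{(nx)^{1-2s}}{1-2s}\Big)+\frac{\zeta(2s)}2+\frac{x^{1-2s}\zeta(2s-1)}{2s-1}.
\end{equation}
This continues $\psi_s^+$ to $\mathrm{Re}(s)>0$, $s\neq1$, locally uniformly in $x$, and gives $\psi^+_{1/2}=-\mathcal F_1$.

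Let $\Red(\B)=\{w_1,\dots,w_r\}$ be the cycle of reduced numbers of $\B$. Thus $w_k>1>w_k'>0$ and $w_{k-1}=b_{k-1}-1/w_k$, with integers $b_k\ge2$.

\begin{theorem}\label{formula}
For $\mathrm{Re}(s)>0$ and $s\ne1$,
\begin{equation}\label{allS}
D^{s/2}\zeta(s,\B)=\frac{\Gamma(2s)}{\Gamma(s)^2}\sum_{w\in\Red(\B)}\int_{w'}^{w}\Big(\frac{(w-x)(x-w')}{w-w'}\Big)^{s-1}\psi_s^+(x)\,dx .
\end{equation}
In particular, $D^{1/4}\zeta(\frac12,\B)=-\sum_{w\in\Red(\B)}M(w,w')$, where
\[
M(w,w'):=\frac{\sqrt{w-w'}}{\pi}\int_{w'}^w\frac{\mathcal F_1(x)\,dx}{\sqrt{(w-x)(x-w')}} .
\]
\end{theorem}

\begin{remark}
For integers $s\ge2$, \eqref{allS} is a form of the formula of Vlasenko and Zagier \cite{vz}, and the extension to other $s$ is elementary. For $k\ge3$, the higher Herglotz function $\mathscr F_k(x)=\sum_{n\ge1}n^{1-k}\psi(nx)$ satisfies
\[
\mathscr F_k^{(k-1)}(x)=(-1)^k(k-1)!\sum_{p\ge1,\,q\ge0}(px+q)^{-k}.
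\]
So the functions of odd index $k$ govern the values $\zeta(k/2,\B)$ at half-integers.
\end{remark}

\section{Universal optimality}\label{optimal}

Let $X$ be the space of lattices of covolume $1$ in $\mathbb R^2$, with the flow $g_r:=\mathrm{diag}(e^r,e^{-r})$. An \emph{invariant measure} is a Borel probability measure on $X$ preserved by this flow. For $t>0$ put
\[
\Theta(t;\Lambda):=\sum_{0\ne v\in\Lambda}e^{-\pi t|v|^2},\qquad
\Theta(t;\mu):=\int_X\Theta(t;\Lambda)\,d\mu(\Lambda)\in(0,\infty].
\]

An ideal $\mathfrak b\in\B^{-1}$ gives the lattice
\[
\Lambda_{\B}:=(N\mathfrak b\sqrt D)^{-1/2}\{(\alpha,\alpha'):\alpha\in\mathfrak b\},
\]
whose orbit is closed of period $\log\varepsilon$. Let $\mu_\B$ be the invariant measure on this orbit. For $\mathbb Q(\sqrt5)$ we write $\Lambda_*$ and $\mu_*$.

In Lemma \ref{coding} we attach to each invariant measure a stationary continued fraction. We denote by $\ell(\mu)$ the mean logarithm of its complete quotients. For $\mu_\B$ this is $(\log\varepsilon)/m$, where $m$ is the least even period of the ordinary continued fraction of the class.

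\begin{theorem}[\textbf{Universal optimality}]\label{main}
Let $\mu\neq\mu_*$ be an invariant measure. Then
\[
\Theta(t;\mu)>\Theta(t;\mu_*)\qquad\text{for every } t>0 .
\]
More precisely, $\ell(\mu)>\log\phi$, and for $t\ge1$
\begin{equation}\label{gap}
\Theta(t;\mu)-\Theta(t;\mu_*)\ \ge\ \frac18\Big(1-\frac{\log\phi}{\ell(\mu)}\Big)K_0\Big(\frac{2\pi t}{\sqrt5}\Big),
\end{equation}
where $K_0$ is the modified Bessel function.
\end{theorem}

The term \emph{universal optimality} is taken from Cohn and Kumar \cite{cohn}, and refers to the first part of the following corollary.

\begin{corollary}\label{energy}\leavevmode
\begin{enumerate}
\item For every completely monotone $f$ on $(0,\infty)$, the mean of $\sum_{0\ne v\in\Lambda}f(|v|^2)$ is minimized, among invariant measures, by $\mu_*$.
\item For every $\Lambda\in X$ and every $t>0$,
\[
\liminf_{T\to\infty}\frac1T\int_0^T\Theta(t;g_r\Lambda)\,dr\ \ge\ \Theta(t;\mu_*).
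\]
\end{enumerate}
\end{corollary}

\section{Arithmetic Applications}\label{arith}

\subsection{The minimal zeta function}

\begin{theorem}\label{zeta}
Let $\B$ be a narrow ideal class of a real quadratic field other than $\mathbb Q(\sqrt5)$. Then
\[
\Delta(s):=\pi^{-s}\Gamma(s/2)^2\big(Z(s,\B)-Z_*(s)\big)
\]
is entire and positive on the real line, and all its derivatives are positive for $s>\frac12$. In particular, \eqref{intro} holds.
\end{theorem}

The definition \eqref{Z} and the proof apply unchanged to classes of invertible ideals of real quadratic orders. In that generality the minimum determines the whole range.

\begin{proposition}\label{range}
Fix $s>0$. As $\B$ runs over the classes of all real quadratic orders, the numbers $Z(s,\B)-Z_*(s)$ form a dense subset of $[0,\infty)$.
\end{proposition}

\subsection{Kronecker limit inequalities}

Zagier \cite{zag} proved that the constant term of $D^{s/2}\zeta(s,\B)$ at $s=1$ is $\sum_{w\in\Red(\B)}P(w,w')$. Here
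\[
P(x,y):=F(x)-F(y)+\mathrm{Li}_2\Big(\frac yx\Big)-\frac{\pi^2}6+\Big(\gamma-\frac12\log(x-y)+\frac14\log\frac xy\Big)\log\frac xy ,
\]
and $F(x):=\sum_{n\ge1}(\psi(nx)-\log(nx))/n$ is the Herglotz function. For integers $k\ge2$, Vlasenko and Zagier \cite[Theorem 2]{vz} proved that
\[
D^{k/2}\zeta(k,\B)=\sum_{w\in\Red(\B)}(\mathscr D_{k-1}\mathscr F_{2k})(w,w'),
\]
with an explicit differential operator $\mathscr D_{k-1}$. Inserting these formulas and Theorem \ref{formula} into \eqref{intro} gives the next result.

\begin{corollary}\label{kron}
In each sum below, let $w$ run through $\Red(\B)$ and then through $\Red(\B^*)$. Then
\begin{align*}
\sum_w P(w,w')&\ \ge\ \frac{\log\varepsilon}{\log\phi}\,P(\phi^2,\phi^{-2}),\\
\sum_w(\mathscr D_{k-1}\mathscr F_{2k})(w,w')&\ \ge\ \frac{\log\varepsilon}{\log\phi}\,5^{k/2}\zeta(k)L(k,\chi_5)\qquad(k\ge2),\\
\sum_w M(w,w')&\ \le\ \frac{\log\varepsilon}{\log\phi}\,M(\phi^2,\phi^{-2}).
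\end{align*}
Each is an equality exactly when $D=5$.
\end{corollary}

\subsection{A numerical illustration}

Suppose that $K$ has class number one and fundamental unit $\varepsilon_0$. Then $2Z(-1,\B)=\zeta_K(-1)/(\sqrt D\log\varepsilon_0)$. By Theorem \ref{zeta} this is smallest for $D=5$, as the table illustrates.

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$D$&5&8&12&13&17&21\\ \hline
$\zeta_K(-1)$&$1/30$&$1/12$&$1/6$&$1/6$&$1/3$&$1/3$\\ \hline
$\log\varepsilon_0$&0.4812&0.8814&1.3170&1.1948&2.0947&1.5668\\ \hline
$2Z(-1,\B)$&0.0310&0.0334&0.0365&0.0387&0.0386&0.0464\\ \hline
\end{tabular}
\end{center}

\section{Proofs}\label{proofs}

We begin with the properties of $K_0$ that will be needed. Put
\[
R(z):=-\frac{zK_0'(z)}{K_0(z)},\qquad
T(x):=\begin{cases}x,&0<x\le3,\\ 3+3\log(x/3),&x\ge3.\end{cases}
\]
The function $T$ is increasing, $T(x)\le x$, and $u\mapsto T(e^u)$ is convex.

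\begin{lemma}\label{bessel}
Let $z>0$.
\begin{enumerate}
\item The function $u\mapsto K_0(ze^u)$ is convex, and $K_0(mz)\le e^{-(m-1)z}K_0(z)$ for $m\ge1$.
\item We have $z+\frac{2z}{4z+1}\le R(z)\le z+\frac12$. In particular, $R(z)>\frac{13}4$ for $z\ge2.8$.
\item Let $z\ge2.8$, $\sigma>0$ and $\tilde\sigma\le\min(\sigma,T(\sigma)+1)$. Then
\[
K_0\Big(\frac{z\sqrt5}{\sigma}\Big)\ \ge\ K_0(z)\Big(1+R(z)\Big(\frac{\tilde\sigma}{\sqrt5}-1\Big)\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Bessel's equation reads $(z\,\frac d{dz})^2K_0=z^2K_0$, which gives the convexity. The inequality follows from
\[
K_0(z)=\int_0^\infty\frac{e^{-z(1+v)}}{\sqrt{v(v+2)}}\,dv .
\]

(2) Let $\langle\cdot\rangle$ denote the mean with respect to the probability density proportional to this integrand. Then $R(z)=z(1+\langle v\rangle)$. Integrating the derivative of $e^{-zv}\sqrt{v/(v+2)}$ over $(0,\infty)$ gives
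\[
z\langle v\rangle=\frac12-\Big\langle\frac{v}{2(v+2)}\Big\rangle .
\]
The right side lies between $\frac12-\frac14\langle v\rangle$ and $\frac12$. Hence $\frac2{4z+1}\le\langle v\rangle\le\frac1{2z}$.

(3) Write $R=R(z)$, $\rho=\sigma/\sqrt5$ and $G(\rho)=K_0(z/\rho)/K_0(z)$. By Jensen's inequality,
\[
G(\rho)=\big\langle e^{z(1-1/\rho)(1+v)}\big\rangle\ge e^{R(1-1/\rho)} .
\]
We claim that
\begin{equation}\label{linear}
G(\rho)\ge1+R(\rho-1)\qquad(0<\rho\le3).
\end{equation}
We may assume that the right side is positive. The function
\[
h(\rho):=R(1-1/\rho)-\log\big(1+R(\rho-1)\big)
\]
has a derivative with the sign of $(\rho-1)(R-1-\rho)$. Also $h(1)=0$, and $h(3)=\frac23R-\log(1+2R)>0$ because $R>3$. So $h\ge0$ up to $\rho=3$. This proves \eqref{linear}, and hence (3) for $\rho\le3$.

For $\rho\ge3$ we use that $G$ is convex in $\log\rho$, with $G(1)=1$ and $G(3)\ge1+2R$. This gives
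\[
\frac{G(\rho)-1}{R}\ge\frac{2\log\rho}{\log3}\ge1.82\log\rho .
\]
On the other hand,
\[
\frac{T(\sigma)+1}{\sqrt5}-1=\frac{4+3\log(\sqrt5/3)}{\sqrt5}-1+\frac{3\log\rho}{\sqrt5}\le0.4+1.35\log\rho .
\]
Since $\log\rho>1$, the last expression is less than $1.82\log\rho$.
\end{proof}

\subsection{Period functions and zeta values}

\begin{proof}[\textbf{Proof of Theorem \ref{formula}}]
Let $\mathrm{Re}(s)>1$. Zagier's decomposition \cite{zag} is
\[
D^{s/2}\zeta(s,\B)=\sum_{k=1}^r\sum_{p\ge1,\,q\ge0}Q_k(p,q)^{-s},\qquad Q_k(p,q):=\frac{(pw_k+q)(pw_k'+q)}{w_k-w_k'} .
\]
The relation $w_{k-1}=b_{k-1}-1/w_k$ gives $Q_k(p,0)=Q_{k-1}(0,p)$. So the inner sums may be replaced by starred sums over $p,q\ge0$ without changing the total.

For $A,B>0$, the beta integral gives
\[
(AB)^{-s}=\frac{\Gamma(2s)}{\Gamma(s)^2}\int_0^1\frac{(u(1-u))^{s-1}}{(uA+(1-u)B)^{2s}}\,du .
\]
Take $A=pw_k+q$ and $B=pw_k'+q$, substitute $x=uw_k+(1-u)w_k'$, and sum over $p$ and $q$. Everything converges absolutely, and we obtain \eqref{allS}. By \eqref{cont}, the right side of \eqref{allS} is holomorphic for $\mathrm{Re}(s)>0$, $s\ne1$, so the identity persists there. The value $s=\frac12$ gives the last assertion.
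\end{proof}

\subsection{Continued fractions}

For a sequence $(a_n)_{n\in\mathbb Z}$ of positive integers, put
\[
x_n:=[a_n;a_{n+1},\dots],\qquad y_n:=[0;a_{n-1},a_{n-2},\dots],\qquad\sigma_n:=x_n+y_n .
\]
Then $x_n=a_n+1/x_{n+1}$ and $1/y_{n+1}=a_n+y_n$. It follows that
\begin{equation}\label{sigma}
\sigma_n=\frac1{x_{n+1}}+\frac1{y_{n+1}}=\frac{\sigma_{n+1}}{x_{n+1}y_{n+1}} .
\end{equation}

We recall the classical coding of lattices by such sequences; see, for instance, \cite{ser}. Let $\Lambda\in X$ have no nonzero vector on a coordinate axis. Its relative minima with positive first coordinate form a chain $v_n=(\xi_n,\pm(-1)^n\eta_n)$, where $\xi_n$ decreases from $\infty$ to $0$ and $\eta_n$ increases from $0$ to $\infty$. Any two consecutive vectors form a basis, and $v_{n+1}=v_{n-1}-a_nv_n$ with positive integers $a_n$. Consequently
\[
x_n=\xi_{n-1}/\xi_n,\qquad y_n=\eta_{n-1}/\eta_n,\qquad \xi_n\eta_n=1/\sigma_n ,
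\]
the last identity because the covolume is $1$.

The cones $C_n:=\{\alpha v_{n-1}+\beta v_{n+1}:\alpha>0,\ \beta\ge0\}$ and their negatives partition the complement of the axes. Write $N(v)$ for the absolute value of the product of the coordinates of $v$, and put
\[
k_n(t):=\sum_{v\in\Lambda\cap C_n}K_0\big(2\pi tN(v)\big).
\]
A diagonal map of determinant $\pm1$ sends $v_{n-1}$ to $(x_n,-y_n)/\sqrt{\sigma_n}$ and $v_n$ to $(1,1)/\sqrt{\sigma_n}$. So $k_n(t)$ depends only on $t$ and $(x_n,y_n)$.

\begin{lemma}\label{coding}
To each invariant measure $\mu$ there corresponds a stationary random sequence $(a_n)$ with $\ell(\mu):=\E\log x_0<\infty$ and
\begin{equation}\label{unfold}
\Theta(t;\mu)=\frac{2}{\ell(\mu)}\,\E\,k_0(t).
\end{equation}
The sequence is almost surely constant equal to $1$ if and only if $\mu=\mu_*$.
\end{lemma}

\begin{proof}
A lattice with a nonzero vector on an axis leaves every compact set in one direction of time. By Poincar\'e recurrence, such lattices form a null set.

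Among the remaining lattices, let $\Sigma$ consist of those with some $\xi_n=1$, indexed so that $\xi_0=1$. Every orbit meets $\Sigma$. The orbit of $\Lambda\in\Sigma$ does so at the times $r_n=-\log\xi_n$, and the return map shifts the sequence $(a_n)$. So the flow is a suspension, and there is a measure $\nu$ on $\Sigma$, invariant under the return map, such that
\[
\int_X H\,d\mu=\int_\Sigma\int_0^{r_1}H(g_r\Lambda)\,dr\,d\nu(\Lambda)\qquad(H\ge0).
\]
Taking $H=1$ gives $\int\log x_1\,d\nu=1$. Since $x_1x_2>2$, the measure $\nu$ is finite. We normalize it to a probability measure to define $\E$. Then $\ell(\mu)=1/\nu(\Sigma)$.

Now take $H=\Theta(t;\cdot)$ and sort the vectors by cones. By the invariance of $\nu$, the cone $C_n$ over the time interval $[0,r_1]$ contributes as much as $C_0$ over $[r_{-n},r_{-n+1}]$. These intervals tile $\mathbb R$, and
\begin{equation}\label{gauss}
\int_{\mathbb R}e^{-\pi t|g_rv|^2}\,dr=K_0\big(2\pi tN(v)\big).
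\end{equation}
This proves \eqref{unfold}.

The lattices with all $a_n=1$ are those on the orbit of $\Lambda_*$ or of its mirror image. The two orbits coincide, because $\phi$ is a unit of norm $-1$. A closed orbit carries only one invariant measure, which proves the last assertion.
\end{proof}

Fix such a stationary sequence, and write
\[
\ell:=\E\log x_0,\qquad\delta:=\ell-\log\phi,\qquad p:=\mathrm{Prob}(a_0\ge2).
\]
Since $1<\sigma_n<2x_n$, the function $\log\sigma_n$ is integrable. By \eqref{sigma}, we then have $\E\log(1/y_0)=\ell$. The numbers $1/y_{n+1}=[a_n;a_{n-1},\dots]$ are the complete quotients of the reversed sequence. So the reversed sequence has the same $\ell$, $\delta$ and $p$.

\begin{lemma}\label{defect}
We have $\delta\ge0.32\,p$ and $\E\log^+(\sqrt5/\sigma_0)\le2\phi\,p$.
\end{lemma}

\begin{proof}
From $\phi^2=\phi+1$ we get
\[
x_0\Big(\phi+\frac1{x_0}\Big)=\phi\Big(\phi+\frac1{x_1}+a_0-1\Big).
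\]
Taking logarithms and means gives
\[
\delta=\E\log\Big(1+\frac{a_0-1}{\phi+1/x_1}\Big)\ge p\log(1+\phi^{-2})\ge0.32\,p .
\]

Put $d_n=|1/x_n-1/\phi|$. If $a_0=1$, then $d_0=d_1/(\phi x_0)\le d_1/\phi$. If $a_0\ge2$, then $d_0\le1/\phi$. Hence $\E d_0\le(\E d_0+p)/\phi$, that is, $\E d_0\le\phi p$. For the reversed sequence this says $\E|y_0-1/\phi|\le\phi p$. Since $\sqrt5=1+2/\phi$ and $\sigma_0\ge1+1/x_1+y_0>1$, we have
\[
\log^+(\sqrt5/\sigma_0)\le(\sqrt5-\sigma_0)^+\le d_1+|y_0-1/\phi| .
\]
Taking means gives the second assertion.
\end{proof}

The next lemma is the key step. Comparing neighbouring quotients is an idea familiar from the theorems of Vahlen and Borel on consecutive convergents. Here it is combined with convexity. The resulting inequality is an equality both for $\phi$ and for $1+\sqrt2$.

\begin{lemma}\label{pairing}
Put
\[
\tilde\sigma_n:=\frac12\Big(T(x_n)+y_n+T\Big(\frac1{y_{n+1}}\Big)+\frac1{x_{n+1}}\Big),\qquad
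\kappa:=\frac{\sqrt8-\sqrt5}{\log(1+\sqrt2)-\log\phi}=1.4803\ldots
\]
Then $\tilde\sigma_n\le\min(\sigma_n,T(\sigma_n)+1)$, and
\[
\E\,\tilde\sigma_0\ \ge\ \sqrt5+\kappa\delta .
\]
\end{lemma}

\begin{proof}
The bound $\tilde\sigma_n\le\sigma_n$ follows from $T(x)\le x$ and \eqref{sigma}. The other bound holds because $x_n$ and $1/y_{n+1}$ are less than $\sigma_n$, while $y_n$ and $1/x_{n+1}$ are less than $1$.

Consider the convex function
\[
H(u):=T(e^u)+e^{-u}-\sqrt5-\kappa(u-\log\phi).
\]
It vanishes at both ends of the interval $I=(\log\phi,\log(1+\sqrt2))$, so it is nonnegative outside $I$. Put $u_n=\log x_n$, and call $n$ \emph{bad} if $u_n\in I$. For a bad $n$ there are two cases.
\begin{itemize}
\item If $\phi<x_n<2$, then $x_{n+1}<\phi$ and $x_nx_{n+1}=1+x_{n+1}<\phi^2$.
\item If $2<x_n<1+\sqrt2$, then $x_{n+1}>1+\sqrt2$ and $x_nx_{n+1}=1+2x_{n+1}>(1+\sqrt2)^2$.
\end{itemize}
In both cases $n+1$ is not bad, and $\frac12(u_n+u_{n+1})\notin I$. By convexity,
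\[
H(u_n)+H(u_{n+1})\ge2H\big(\tfrac12(u_n+u_{n+1})\big)\ge0 .
\]
The function $H(u_0)$ is integrable, and the indices $0$ and $-1$ are never both bad. Stationarity therefore gives
\[
\E H(u_0)=\E\big[(H(u_0)+H(u_1))\,\mathbf 1_{0\text{ bad}}\big]+\E\big[H(u_0)\,\mathbf 1_{\text{neither $0$ nor $-1$ bad}}\big]\ge0 .
\]
In other words, $\E\big(T(x_0)+1/x_0\big)\ge\sqrt5+\kappa\delta$. For the reversed sequence this reads $\E\big(T(1/y_0)+y_0\big)\ge\sqrt5+\kappa\delta$. The average of the two left sides is $\E\tilde\sigma_0$.
\end{proof}

\subsection{Universal optimality}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
The dual of a lattice in $X$ is its rotation by a right angle. So Poisson summation gives
\begin{equation}\label{poisson}
1+\Theta(1/t;\mu)=t\big(1+\Theta(t;\mu)\big),
\end{equation}
and it suffices to treat $t\ge1$. Put $z=2\pi t/\sqrt5>2.8$ and $z_{ij}=(i^2+3ij+j^2)z$, and define
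\[
U:=\sum_{i\ge1}K_0(i^2z),\qquad V:=\sum_{i,j\ge1}K_0(z_{ij}),\qquad W:=\sum_{i,j\ge1}R(z_{ij})K_0(z_{ij}).
\]

The cone $C_0$ contains the vectors $iv_{-1}$ with $i\ge1$. Let $k'$ be their contribution to $k_0(t)$. If $a_0=1$, then $v_{-1},v_1$ is a basis, and the other lattice vectors in $C_0$ are $iv_{-1}+jv_1$ with $i,j\ge1$. Let $k''$ be their contribution when $a_0=1$, and put $k''=0$ otherwise. Then $k_0(t)\ge k'+k''$.

For $a_0=1$, the form $N(iv_{-1}+jv_1)$ has positive coefficients and discriminant $1$. Thus
\begin{equation}\label{form}
N(iv_{-1}+jv_1)=\frac{i^2}{\sigma_{-1}}+ij\sqrt{1+\frac4{\sigma_{-1}\sigma_1}}+\frac{j^2}{\sigma_1}.
\end{equation}
For the golden sequence all $\sigma_n$ equal $\sqrt5$, and \eqref{form} equals $(i^2+3ij+j^2)/\sqrt5$. Hence
\begin{equation}\label{golden}
\Theta(t;\mu_*)=\frac{2(U+V)}{\log\phi}.
\end{equation}

\emph{Step 1: multiples of relative minima.} By stationarity,
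\[
\E k'=\sum_{i\ge1}\E\,K_0\big(i^2z\sqrt5/\sigma_0\big).
\]
Apply Lemma \ref{bessel}(3) with $i^2z$ in place of $z$, and then Lemma \ref{pairing}. Since $\delta\ge0$ and $\frac{13}4\kappa/\sqrt5>2.15$, we obtain
\begin{equation}\label{step1}
\E k'\ \ge\ \sum_{i\ge1}K_0(i^2z)\Big(1+\frac{R(i^2z)\,\kappa\,\delta}{\sqrt5}\Big)\ \ge\ U(1+2.15\,\delta).
\end{equation}

\emph{Step 2: the other vectors.} Suppose that $a_0=1$, and put
\[
\lambda:=\log^+(\sqrt5/\sigma_{-1})+\log^+(\sqrt5/\sigma_1).
\]
Each coefficient in \eqref{form} is at most $e^\lambda$ times its value for the golden sequence. So $2\pi tN(iv_{-1}+jv_1)\le z_{ij}e^\lambda$. The function $K_0$ is decreasing, and by Lemma \ref{bessel}(1) it lies above its tangent in the logarithmic variable. Hence
\[
k''\ \ge\ \sum_{i,j\ge1}K_0(z_{ij}e^\lambda)\ \ge\ V-\lambda W\qquad\text{when }a_0=1.
\]
Lemma \ref{defect} gives $\E\lambda\le4\phi p$, and $V\le W$. Therefore
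\begin{equation}\label{step2}
\E k''\ \ge\ (1-p)V-4\phi pW\ \ge\ V-7.5\,pW .
\end{equation}

To bound $W$, note that $m=i^2+3ij+j^2$ takes the value $5$ once. All its other values are at least $11$, and a value $m$ is taken at most $m$ times. By Lemma \ref{bessel}(1) and (2),
\[
R(mz)K_0(mz)\le\big(mz+\tfrac12\big)e^{-(m-1)z}K_0(z).
\]
The factor in front of $K_0(z)$ decreases in $z$ for $z\ge2.8$. Thus
\begin{equation}\label{W}
\frac{W}{K_0(z)}\le14.5\,e^{-11.2}+\sum_{m\ge11}3m^2e^{-2.8(m-1)}<2\cdot10^{-4}.
\end{equation}

\emph{Step 3: conclusion.} By \eqref{W} and $p\le\delta/0.32$, we have $7.5\,pW\le0.005\,\delta K_0(z)$. Also $1/\log\phi<2.08$, so $V/\log\phi\le0.001\,K_0(z)$. Adding \eqref{step1} and \eqref{step2}, and using $U\ge K_0(z)$, we find
\begin{align*}
\E k_0(t)&\ge(U+V)\Big(1+\frac\delta{\log\phi}\Big)+(0.07-0.005-0.001)\,\delta K_0(z)\\
&\ge\frac{(U+V)\,\ell}{\log\phi}+\frac{\delta}{16}K_0(z).
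\end{align*}
Multiplying by $2/\ell$ and using \eqref{unfold} and \eqref{golden} gives \eqref{gap}. Finally, $\mu\ne\mu_*$ implies $p>0$ by Lemma \ref{coding}, and hence $\delta>0$ by Lemma \ref{defect}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{energy}}]
(1) By Bernstein's theorem, $f(u)=\int_{[0,\infty)}e^{-\pi tu}\,d\omega(t)$ for a positive measure $\omega$. Integrate the inequality of Theorem \ref{main} against $\omega$. An atom at $t=0$ makes both means infinite.

(2) We may assume that the lower limit is finite, and we choose $T_j\to\infty$ attaining it. The function $\Theta(t;\cdot)$ is continuous, and it is proper by Mahler's criterion. So the time averages over $[0,T_j]$ form a tight family of probability measures. Any weak limit $\mu$ is invariant, and $\Theta(t;\mu)$ is at most the lower limit. Theorem \ref{main} completes the proof.
\end{proof}

\subsection{Arithmetic applications}

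\begin{proof}[\textbf{Proof of Theorem \ref{zeta}}]
We follow Hecke \cite{hec}. The pairs $\pm\alpha$ of nonzero elements of $\mathfrak b$, taken modulo $\varepsilon^{\mathbb Z}$, correspond to the integral ideals $\mathfrak a=\alpha\mathfrak b^{-1}$. Those of positive norm give the class $\B$, and those of negative norm give $\B^*$. The associated vector of $\Lambda_\B$ has $N(v)=N\mathfrak a/\sqrt D$. So \eqref{gauss} gives
\[
\Theta(t;\mu_\B)=\frac2{\log\varepsilon}\Big(\sum_{\mathfrak a\in\B}+\sum_{\mathfrak a\in\B^*}\Big)K_0\Big(\frac{2\pi tN\mathfrak a}{\sqrt D}\Big).
\]
We have $\int_0^\infty K_0(2\pi ct)\,t^{s-1}dt=\frac14\Gamma(s/2)^2(\pi c)^{-s}$. Take Mellin transforms for $\mathrm{Re}(s)>1$ and apply \eqref{poisson} on $(0,1)$. This yields
\[
\pi^{-s}\Gamma(s/2)^2Z(s,\B)=\frac1{s(s-1)}+\int_1^\infty\Theta(t;\mu_\B)\,(t^s+t^{1-s})\,\frac{dt}t .
\]
The integral is entire, because $\Theta(t;\mu_\B)$ decays exponentially. Subtracting the same identity for $\mathbb Q(\sqrt5)$ gives
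\begin{equation}\label{Delta}
\Delta(s)=\int_1^\infty\big(\Theta(t;\mu_\B)-\Theta(t;\mu_*)\big)(t^s+t^{1-s})\,\frac{dt}t .
\end{equation}

The complete quotients of $\Lambda_\B$ lie in $K$, so $\mu_\B\ne\mu_*$. By Theorem \ref{main}, the integrand is positive for real $s$. The $j$th derivative of $t^s+t^{1-s}$ is $(\log t)^j(t^s+(-1)^jt^{1-s})$, which is positive for $t>1$ and $s>\frac12$. This proves the assertion about derivatives.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{range}}]
Every periodic sequence $(a_n)$ is the sequence of a class of some real quadratic order, namely the class given by $\mathbb Z+\mathbb Zx_0$. It suffices to show that the corresponding values \eqref{Delta} are dense in $[0,\infty)$.

Let $\Delta_a$ and $\ell_a$ be the values of $\Delta(s)$ and $\ell$ for the constant sequence $a$. For this sequence $\sigma_n>a$. Hence $k_0(t)\ge\lfloor\sqrt a\rfloor K_0(2\pi t)$, while $\ell_a<\log(a+1)$. By \eqref{unfold} and \eqref{Delta}, $\Delta_a\to\infty$ as $a\to\infty$.

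Fix positive integers $a,b,c$, and take the period consisting of $bj$ ones followed by $cj$ copies of $a$. As $j\to\infty$, the law of the stationary sequence converges weakly to the mixture of the two constant sequences with weights in the ratio $b:c$. On the compact space $\{1,a\}^{\mathbb Z}$, the functions $\log x_0$ and $k_0(t)$ are continuous, and $k_0(t)$ decays exponentially in $t$, uniformly. By \eqref{unfold} and \eqref{Delta}, the values $\Delta(s)$ converge to
\[
\frac{c\,\ell_a}{b\,\ell_1+c\,\ell_a}\,\Delta_a .
\]
As $b$ and $c$ vary, these limits are dense in $[0,\Delta_a]$. Letting $a\to\infty$ completes the proof.
\end{proof}

\end{document}
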